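\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Setting}[Theorem]{Setting}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\He}{\mathbb H}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\h}{{\sf h}}
\newcommand{\HH}{{\sf H}}
\newcommand{\pp}{{\sf p}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\d}{{\mathrm d}}

\title{Bi-Lipschitz embeddings of $\RCD(K,N)$ spaces into $L^p$}
\author{Claude}
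\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $\RCD(0,N)$ space, and every bounded subset of an $\RCD(K,N)$ space, admits a bi-Lipschitz embedding into $L^p$ for every finite $p\geq C_0N^3$, with a uniform bound on the distortion. No lower bound on the volume is assumed, and the result is new for smooth manifolds as well.

The proof rests on:
\begin{itemize}
\item[-] an almost splitting theorem with polynomial errors, obtained from the second order differentiation formula,
\item[-] maps whose gradient is controlled by the rate at which the heat flow contracts the distance,
\item[-] a system of stopping scales which selects the maps to be used.
\end{itemize}
We also construct a complete manifold with positive Ricci curvature which embeds in no $L^p$ with $1\leq p<4$. In particular, a lower Ricci bound does not imply bi-Lipschitz embeddability into Euclidean or Hilbert space.
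\end{abstract}

\tableofcontents

\section{Introduction}

A central question about spaces with Ricci curvature bounded from below is how close they are to being linear. For finite-dimensional $\RCD(K,N)$ spaces much is known once a singular set is discarded. By Mondino--Naber \cite{MN}, almost all of the space is covered by countably many Borel sets which are bi-Lipschitz to subsets of Euclidean spaces. In the non-collapsed case, the recent preprint \cite{OA} provides bi-Lipschitz coordinates around each regular point. Information valid at all points is harder to obtain. Important examples are the H\"older continuity of the geometry along geodesics and the non-branching property (Colding--Naber \cite{CN}, Deng \cite{De}). In the $\RCD$ setting these rely on the second order differentiation formula of Gigli--Tamanini \cite{GT}.

Here we ask whether the whole space, singular points included, is bi-Lipschitz to a subset of a good linear space. Recall that a map $F$ into a Banach space has \emph{distortion} at most $D$ if a multiple of it satisfies $\sfd(x,y)\leq\|F(x)-F(y)\|\leq D\,\sfd(x,y)$ for all $x,y$. Under bounds on the sectional curvature the problem was studied by Lang--Plaut \cite{LP} and Eriksson-Bique \cite{EB}, and Zolotov \cite{Zo} proved that balls in finite-dimensional Alexandrov spaces embed into Euclidean spaces with controlled distortion. A lower Ricci bound gives the doubling property, so that Assouad's theorem \cite{As} embeds the snowflaked distances $\sfd^{1-\eps}$. It also gives the heat kernel embeddings into $L^2$ studied in \cite{AHPT}. Neither construction controls the distortion of $\sfd$ itself. Nor can the doubling property and the Poincar\'e inequality suffice: the Heisenberg group has both and embeds in no uniformly convex Banach space \cite{CK}.

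Our main result is the following.

\begin{Theorem}[Embedding into $L^p$]\label{thm:main}
There is an absolute constant $C_0$ such that for $N\in[1,\infty)$ and $C_0N^3\leq p<\infty$ the following holds.
\begin{itemize}
\item[i)] Every $\RCD(0,N)$ space embeds into $L^p(0,1)$ with distortion at most $C(N,p)$.
\item[ii)] For $K<0$, every subset of diameter at most $D$ of an $\RCD(K,N)$ space embeds into $L^p(0,1)$ with distortion at most $C(N,p,|K|D^2)$.
\end{itemize}
\end{Theorem}

Since these spaces are infinitesimally Hilbertian, one might expect $p=2$ to work. It does not, even for smooth manifolds.

\begin{Theorem}[No embedding below the exponent 4]\label{thm:neg}
There are an integer $n$, a complete Riemannian $n$-manifold $\mathcal M$ with $\Ric>0$, and a pointed Gromov--Hausdorff limit $(\X,o)$ of such manifolds, with the following property. If $1\leq p<4$, then neither $\mathcal M$ nor any ball $B_r(o)\subset\X$ admits a bi-Lipschitz embedding into $L^p(0,1)$. In particular, they embed in no Euclidean or Hilbert space.
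\end{Theorem}

A few comments on the statements:
\begin{itemize}
\item[-] Theorem \ref{thm:main} covers collapsed spaces, where the dimension seen at a given scale may change infinitely often and the singular set may be fractal \cite{PW}.
\item[-] We do not determine the optimal exponent. For large $N$ the two theorems place it between $4$ and $C_0N^3$, and we do not know whether it stays bounded as $N\to\infty$.
\end{itemize}

Every obstruction to embeddability into uniformly convex spaces now becomes a restriction on \emph{subsets} of $\RCD$ spaces. We record two instances. The first can be read as a quantitative and bi-Lipschitz invariant counterpart of non-branching.

\begin{Corollary}\label{cor}
Let $\X$ be an $\RCD(0,N)$ space and $p$ as in Theorem \ref{thm:main}.
\begin{itemize}
\item[i)] Every embedding into $\X$ of the complete binary tree of depth $m$ has distortion at least $c(N,p)(\log m)^{1/p}$.
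\item[ii)] A finitely generated group which embeds quasi-isometrically into $\X$ is virtually abelian.
\end{itemize}
\end{Corollary}

\bigskip

We now outline the proof of Theorem \ref{thm:main}. Assouad's construction uses bump functions at every dyadic scale, and without snowflaking the sum of their gradients diverges. We therefore need a summable quantity to which these gradients can be charged. Suppose that $K=0$ and let $\sfd_R(x,y)$ be the $W_1$-distance between the heat kernels at time $R^2$ centred at $x$ and $y$. (Distances between heat kernels were studied, for $W_2$, by Gigli--Mantegazza \cite{GM}.) The function $R\mapsto\sfd_R$ is non-increasing, so the losses $\sfd_r-\sfd_R$ over disjoint windows of scales $[r,R]$ add up to at most $\sfd$. We look for maps $G_{r,R}$ at scale $r$ satisfying, roughly,
\begin{equation}\label{eq:intro}
\|G_{r,R}(x)-G_{r,R}(y)\|^p\leq C\,\sfd^{p-1}(x,y)\,(\sfd_r-\sfd_R)(x,y).
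\end{equation}
There are three steps.
\begin{itemize}
\item[-] \underline{Splitting} (Section \ref{sec:split}). If the loss in some direction is small, the space almost splits in that direction. We prove this with polynomial errors, following the Pythagorean argument of Cheeger--Colding \cite{CC} and using the formula of \cite{GT}. We then show that the resulting translations almost preserve the distances $\sfd_R$ too.
\item[-] \underline{A single window} (Section \ref{sec:window}). By projecting along these translations at a sequence of lengths, we obtain a map which obeys \eqref{eq:intro} and detects every direction that is not close to a splitting one.
\item[-] \underline{Choice of the windows} (Section \ref{sec:proof}). Different directions can be contracted at very different rates, so one sequence of windows is not enough. For each $k$ we use a sequence in which a window ends when at most $k$ independent directions have survived it. If none of the maps separated a given pair of points, a downward induction on $k$ would produce a direction surviving a window that has no survivors.
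\end{itemize}
The manifolds of Theorem \ref{thm:neg} (Section \ref{sec:neg}) are warped over a Heisenberg group, as in Wei \cite{We}. A twist of size $\tau$ at one scale forces horizontal lengths to change by $\tau^2$ to keep the Ricci curvature positive, whereas it costs $\tau^{p/2}$ to an embedding into $L^p$, $p\geq2$. For $p<4$ the first quantity can be summable over the scales while the second is not.

The standard facts about $\RCD$ spaces that we use are listed in the Appendix.

\section{Heat kernel distances and almost splitting}\label{sec:split}

\subsection{The setting}

The following conventions apply in Sections \ref{sec:split}--\ref{sec:proof}.

\begin{Setting}\label{set}
$(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with full support, $K\leq0$, and $R_*>0$ satisfies $|K|R_*^2\leq1$. We put
\[
A:=500N,\qquad M:=100A,
\]
and fix a finite $p\geq8AM^2$. Unless otherwise stated, $C$ denotes a constant depending only on $N$ and $p$. By the Bishop--Gromov inequality we can fix $n_0=n_0(N)$ such that, for $r\leq R_*$, no ball of radius $2r$ contains $n_0$ points at mutual distances at least $r$.

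The heat flow is $\h_t$, the heat kernel measure centred at $x$ is $\pp_t[x]$, and $\HH_t:=e^{Kt}\h_t$. For $0\leq R\leq R_*$ we set
\[
\LL_R:=\{\HH_{R^2}f:\ \Lip f\leq1\},\qquad
\sfd_R(x,y):=\max_{u\in\LL_R}\big(u(y)-u(x)\big)=e^{KR^2}W_1(\pp_{R^2}[x],\pp_{R^2}[y]).
\]
For $R>R_*$, $\LL_R$ consists of the constants and $\sfd_R:=0$. Finally, for $0\leq s\leq R$,
\[
\delta_{s,R}:=\sum_{i\geq0}2^{-i-1}(\sfd_s-\sfd_{2^iR}),\qquad \delta_R:=\delta_{0,R},
\]
and $\rho_R$ is the largest pseudodistance bounded above by $\sfd^{1-1/p}\delta_R^{1/p}$.
\end{Setting}

The setting is invariant under rescaling. By \eqref{A:be}, $\LL_R$ and $\sfd_R$ decrease as $R$ increases, and $\sfd_0=\sfd$. Keeping a single term of the series gives
\begin{equation}\label{eq:tail}
\sfd-\sfd_{R'}\leq4\frac{R'}R\,\delta_R\quad\text{for }R'\geq R,\qquad\qquad \sfd\leq4\max\{1,R_*/R\}\,\delta_R.
\end{equation}
We call $u$ \emph{$\theta$-tight on the pair} $(x,y)$ if $x\neq y$ and $u(y)-u(x)\geq(1-\theta)\sfd(x,y)$. We call it $\theta$-tight on a set if it is so on some pair of points of that set.

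The first lemma says that a smoothed function has almost the same slope on all nearby pairs on which a given $u$ is tight.

\begin{Lemma}\label{lem:slope}
Let $u,G\in\LL_R$ with $0<R\leq R_*$, and $z\in\X$. There is $c\in\R$ such that, whenever $x,y\in B_\ell(z)$ and $u$ is $\theta$-tight on $(x,y)$,
\[
\Big|\frac{G(y)-G(x)}{\sfd(x,y)}-c\Big|\leq C\Big(\sqrt\theta+\frac\ell R\Big).
\]
\end{Lemma}
\begin{proof}
Write $u=\HH_{R^2}f$, $G=\HH_{R^2}g$ with $f,g$ 1-Lipschitz, and put $c:=\h_{R^2}\langle\nabla f,\nabla g\rangle(z)$. By \eqref{A:be} and \eqref{A:rev}, for $\eta\in\R$ the Lipschitz constant of $u+\eta G$ on $B_\ell(z)$ is at most $1+\eta c+C|\eta|\ell/R+\eta^2/2$. Test this on $(x,y)$ with $\eta=\pm\sqrt\theta$.
\end{proof}

\subsection{Approximate translations}

\begin{Proposition}[Almost splitting with polynomial errors]\label{pro:split}
Let $0<\eps\leq\eps_0(N)$, $\theta:=\eps^A$, $\bar R\leq R_*$ and $0<\ell\leq\theta\bar R$. Let $k\leq n_0$ and let $f_1,\dots,f_k$ be 1-Lipschitz functions such that each $u_i:=\HH_{\bar R^2}f_i$ is $\theta$-tight on $B_\ell(z)$. Put
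\[
U:=(u_1,\dots,u_k),\qquad\Gamma_{ij}:=\h_{\bar R^2}\langle\nabla f_i,\nabla f_j\rangle(z),\qquad|a|_\Gamma^2:=a\cdot\Gamma a.
\]
Then $1-\eps^2\leq\Gamma_{ii}\leq1$, and there are maps $T_a:B_\ell(z)\to\X$, for $a\in\R^k$ with $|a|\leq\ell$, such that $T_0$ is the identity and the following holds for $x,y\in B_\ell(z)$, $|a|,|b|\leq\ell$ and $0\leq R\leq\theta\bar R$:
\begin{subequations}
\begin{align}
&|U(T_ay)-U(y)-\Gamma a|\leq\eps\ell,\label{eq:a}\\
&\big|\sfd^2(T_ax,T_by)-\sfd^2(x,y)-2(b-a)\cdot(U(y)-U(x))-|b-a|_\Gamma^2\big|\leq\eps^2\ell^2,\label{eq:b}\\
&|a\cdot(U(y)-U(x))|\leq|a|_\Gamma\,\sfd_R(x,y)+\eps|a|\,\sfd(x,y),\label{eq:c}\\
&\big|\sfd_R(T_ay,T_by)-|b-a|_\Gamma\big|\leq\eps\ell,\label{eq:d}\\
&|\sfd_R(T_ax,T_ay)-\sfd_R(x,y)|\leq\eps\ell.\label{eq:e}
\end{align}
\end{subequations}
\end{Proposition}

\begin{proof}
Rescale so that $\ell=1$. Then $\bar R\geq1/\theta$ and $|K|\leq\theta^2$. Put $\lambda:=\eps^{-10}$ and $B_r:=B_r(z)$. We construct $T_a$ on the larger ball $B_{2\lambda}$.

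\medskip\noindent{\bf Integral estimates.} Let $t:=(40\lambda)^2$ and $v_i:=\HH_{\bar R^2-t}f_i$. By tightness and \eqref{A:be}, $\h_t(1-|\nabla v_i|^2)\leq3\theta$ at some point of $B_3$. Moreover $\Lip(u_i-v_i)\leq Ct\theta^2\leq\theta$ by \eqref{A:lap}. Hence \eqref{A:gauss} gives
\[
\fint_{B_{30\lambda}}(1-|\nabla u_i|^2)\,\d\mm\leq C\theta.
\]
The matrix $\h_{\bar R^2}\langle\nabla f_i,\nabla f_j\rangle-\langle\nabla u_i,\nabla u_j\rangle$ is positive semidefinite by \eqref{A:be}, and its diagonal entries are at most $1-|\nabla u_i|^2$. By \eqref{A:rev}, its first term differs from $\Gamma$ by at most $C\lambda\theta$ on $B_{30\lambda}$. Also $|\Delta u_i|\leq C\theta$ by \eqref{A:lap}. Using \eqref{A:boch} we obtain
\begin{equation}\label{eq:int}
\fint_{B_{20\lambda}}\Big(|\langle\nabla u_i,\nabla u_j\rangle-\Gamma_{ij}|+|\Hess u_i|^2\Big)\d\mm\leq C\lambda\theta,
\end{equation}
and the bound on $\Gamma_{ii}$ follows.

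\medskip\noindent{\bf Proof of \eqref{eq:a} and \eqref{eq:b}.} Fix $|a|\leq1$, $y\in B_{2\lambda}$ and $x\in B_{4\lambda}$, and put $v:=a\cdot U$, $s:=|a|_\Gamma$. Let $\mu,\nu_0$ be the normalized restrictions of $\mm$ to the balls of radius $\eps^{100}$ centred at $x,y$. For $\tau\in[0,1]$ let $\nu_\tau$ be the image of $\nu_0$ under the flow of $\nabla v$, cut off outside $B_{20\lambda}$. By Bishop--Gromov and facts (F1), (F2) of the Appendix, all these measures, and the $W_2$-geodesics from $\mu$ to $\nu_\tau$, are supported in $B_{20\lambda}$ and have densities at most $C\eps^{-110N}/\mm(B_{20\lambda})$. The choice of $A$ gives $\lambda^2\eps^{-110N}(\lambda\theta)^{1/2}\leq\eps^{100}$. Thus \eqref{eq:int} yields
\begin{equation}\label{eq:mean}
\int U\,\d\nu_\tau=U(y)+\tau\Gamma a+O(\eps^{100}).
\end{equation}
Let $(\mu_\sigma)_{\sigma\in[0,1]}$ be the geodesic from $\mu$ to $\nu_\tau$. By the second order differentiation formula (F3) and \eqref{eq:int}, the second derivative of $\sigma\mapsto\int v\,\d\mu_\sigma$ is $O(\eps^{100})$. By (F1) and (F3), its first derivative at $\sigma=1$ equals $\frac{\d}{\d\tau}\frac12W_2^2(\mu,\nu_\tau)$ for a.e.\ $\tau$. Therefore
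\[
\frac\d{\d\tau}\frac12W_2^2(\mu,\nu_\tau)=\int v\,\d\nu_\tau-\int v\,\d\mu+O(\eps^{100})=v(y)-v(x)+\tau s^2+O(\eps^{100}).
\]
Integrating in $\tau$ we get
\[
\int\sfd^2(x,\cdot)\,\d\nu_1=\sfd^2(x,y)+2(v(y)-v(x))+s^2+O(\eps^{90})\qquad\forall x\in B_{4\lambda}.
\]
The choice $x=y$ gives $\int\sfd^2(y,\cdot)\,\d\nu_1=s^2+O(\eps^{90})$. Integrating the identity in $x$ against $\nu_1$ and using \eqref{eq:mean}, we then find $\iint\sfd^2\,\d\nu_1\d\nu_1=O(\eps^{90})$. So $\nu_1$ is within $W_2$-distance $C\eps^{45}$ of the Dirac mass at some point $T_ay$, and
\begin{equation}\label{eq:pyth}
\begin{split}
U(T_ay)&=U(y)+\Gamma a+O(\eps^{35}),\\
\sfd^2(x,T_ay)&=\sfd^2(x,y)+2a\cdot(U(y)-U(x))+|a|^2_\Gamma+O(\eps^{35}).
\end{split}
\end{equation}
For $a=0$ we take the identity. For $a\neq0$ we may take $T_a$ constant on the pieces of a fine Borel partition, hence Borel. Two applications of \eqref{eq:pyth} give \eqref{eq:b} on $B_{2\lambda}$, with error $O(\eps^{35})$.

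\medskip\noindent{\bf Proof of \eqref{eq:c} and \eqref{eq:d}.} Let $g:=\HH_{\bar R^2-R^2}\sum_ia_if_i$, so that $v=\HH_{R^2}g$. By \eqref{A:be},
\[
|\nabla g|^2\leq\gamma:=\h_{\bar R^2-R^2}\Big|\sum_ia_i\nabla f_i\Big|^2.
\]
The function $\gamma$ is $C|a|^2/\bar R$-Lipschitz and $\h_{R^2}\gamma(z)=s^2$. Hence $g$ is $s'$-Lipschitz on $B_{\sqrt\theta\bar R}$, with $s':=s+C\theta^{1/4}|a|$. Let $\tilde g$ be an $s'$-Lipschitz extension of this restriction. For $x\in B_{6\lambda}$ we have $|g-\tilde g|\leq C|a|\,\sfd^2(x,\cdot)/(\sqrt\theta\bar R)$. So by \eqref{A:rev} and \eqref{A:gauss}, the function $w:=\HH_{R^2}\tilde g/s'\in\LL_R$ satisfies
\begin{equation}\label{eq:w}
\Lip\big((v-s'w)|_{B_{2\lambda}}\big)\leq C\sqrt\theta\,|a|.
\end{equation}
This proves \eqref{eq:c} on $B_{2\lambda}$, with $C\theta^{1/4}$ in place of $\eps$. Applying it to the vector $b-a$ and the points $T_ay,T_by$, and using \eqref{eq:pyth}, we get the lower bound on $\sfd_R$ in \eqref{eq:d}. The upper bound follows from $\sfd_R\leq\sfd$ and \eqref{eq:b}.

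\medskip\noindent{\bf Proof of \eqref{eq:e}.} If $s\leq\eps/3$ this follows from the triangle inequality, so let $s>\eps/3$.

Suppose that $R\geq\eps^{-2}$. By \eqref{eq:pyth} and \eqref{eq:w}, $w$ is $\eps^{20}$-tight on $(x,T_ax)$ and on $(y,T_ay)$. By Lemma \ref{lem:slope}, every $G\in\LL_R$ satisfies $G(T_ax)-G(x)=G(T_ay)-G(y)+O(\eps^2)$, and \eqref{eq:e} follows.

Suppose that $R<\eps^{-2}$. Let $(Z,Z')$ be a coupling of $\pp_{R^2}[y]$ and $\pp_{R^2}[T_ay]$ given by \eqref{A:coup}, so that $\sfd(Z,Z')\leq s+C\eps^{17}$. Since $|\Delta v|\leq C\theta$, we have $\E[v(Z')-v(Z)]=s^2+O(\eps^{35})$. By \eqref{A:gauss}, the event $Z\notin B_\lambda$ has probability $O(\eps^{20})$. Outside this event \eqref{eq:pyth} gives
\[
\sfd^2(Z',T_aZ)=\sfd^2(Z,Z')-2(v(Z')-v(Z))+s^2+O(\eps^{35}).
\]
Hence $\E[\sfd^2(Z',T_aZ);\,Z\in B_\lambda]\leq C\eps^{17}$. The same holds with $x$ in place of $y$. Glue these two couplings to an optimal coupling of $\pp_{R^2}[x],\pp_{R^2}[y]$, or to one of $\pp_{R^2}[T_ax],\pp_{R^2}[T_ay]$. Since $T_a$ changes distances in $B_\lambda$ by $O(\eps^{17})$, the two $W_1$-distances differ by $O(\eps^8)$.
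\end{proof}

\section{Maps adapted to a window of scales}\label{sec:window}

In Lemmas \ref{lem:smooth}--\ref{lem:E} the lower end of the window is normalized to $1$: we assume $R,R_*\geq1$ and write $\delta:=\delta_R$. The symbol $\ell^p$ stands for $\ell^p(I)$ with $I$ any countable set.

\subsection{Regularization by the heat flow}

\begin{Lemma}\label{lem:smooth}
Let $g:\X\to\ell^p$ be bounded and $\sigma\in(0,1]$.
\begin{itemize}
\item[i)] Assume that $g$ is 1-Lipschitz and that $\|g(x)-g(y)\|\leq\delta(x,y)^{1/M^2}$ whenever $\sfd(x,y)\leq1$. Then $\h_{\sigma^2}g$ is $C(N,p,\sigma)$-Lipschitz with respect to $\rho_R$.
\item[ii)] Assume that $g$ is 1-Lipschitz with respect to $\rho_R$. Then for all $x,y$
\[
\|\h_{\sigma^2}g(x)-\h_{\sigma^2}g(y)\|^p\leq C\,\sfd^{p-1}(x,y)\,\delta_{\sigma,R}(x,y).
\]
\end{itemize}
\end{Lemma}
\begin{proof}
Composing with linear functionals, we may assume that $g$ is real valued. For $R'\geq1$, every element of $\LL_{2R'}$ has the form $\HH_{\sigma^2}v$ with $v\in\LL_{R'}$. So every coupling $(Z,Z')$ of $\pp_{\sigma^2}[x]$ and $\pp_{\sigma^2}[y]$ satisfies $e^{K\sigma^2}\E\,\sfd_{R'}(Z,Z')\geq\sfd_{2R'}(x,y)$. It follows that
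\begin{equation}\label{eq:Edelta}
\begin{aligned}
\E\,\delta(Z,Z')&\leq C\delta(x,y)&&\text{for the coupling in \eqref{A:coup}},\\
\E\,\delta(Z,Z')&\leq C\delta_{\sigma,R}(x,y)&&\text{for a $W_1$-optimal coupling}.
\end{aligned}
\end{equation}
The second line and H\"older's inequality give (ii).

For (i), put $G:=\HH_{\sigma^2}g$ and $\vartheta:=\delta(x,y)/\sfd(x,y)$. We must show that $|G(y)-G(x)|\leq C_\sigma\vartheta^{1/p}\sfd(x,y)$. If a geodesic from $x$ to $y$ is subdivided by points $x_i$, then $\sum\delta(x_i,x_{i+1})\leq\delta(x,y)$. By H\"older's inequality it is therefore enough to consider sufficiently close points. Since $\vartheta\geq1/(4R_*)$ by \eqref{eq:tail}, we may assume $\sfd(x,y)\leq\vartheta$. We may also assume that $\vartheta$ is small.

Put $\theta:=\vartheta^{1/4}$, $\eps:=\theta^{1/A}$ and $\bar R:=R/\theta^2$. By \eqref{eq:tail} some $u\in\LL_{\bar R}$ is $\theta$-tight on $(x,y)$; in particular $\bar R\leq R_*$. Apply Proposition \ref{pro:split} to $u$ on $B_1(x)$ and let $y':=T_sx$, where $s:=\eps^{1/(2M^2)}$. Then $\sfd(x,y')=s+O(\eps)$, the function $u$ is $\sqrt\eps$-tight on $(x,y')$, and $\delta(x,y')\leq C\eps$ by \eqref{eq:d}. The first line of \eqref{eq:Edelta} and Jensen's inequality give $|G(y')-G(x)|\leq C\eps^{1/M^2}=Cs^2$. Lemma \ref{lem:slope}, applied to $u,G\in\LL_\sigma$, now yields
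\[
\frac{|G(y)-G(x)|}{\sfd(x,y)}\leq C\big(s+\eps^{1/4}+s/\sigma\big)\leq C_\sigma\vartheta^{1/(8AM^2)}\leq C_\sigma\vartheta^{1/p}.\qedhere
\]
\end{proof}

\subsection{Projection along the splitting directions}

\begin{Lemma}\label{lem:proj}
Let $z\in\X$ and let $L$ be sufficiently large in terms of $N$. There are $k<n_0$, a Borel map $\Pi:B_{4L}(z)\to\X$ and a map $W:B_{4L}(z)\to\R^k$ such that for $x,y\in B_{4L}(z)$:
\begin{itemize}
\item[i)] $\big|\sfd^2(\Pi x,\Pi y)+|W(x)-W(y)|^2-\sfd^2(x,y)\big|\leq L^{-8}$;
\item[ii)] if $\sfd(x,y)\leq10$ and $\delta(x,y)\leq L^{-M}$, then $\sfd(\Pi x,\Pi y)\leq L^{-3}$;
\item[iii)] there is $y'$ with $\delta(x,y')\leq L^{-3}$ and $\sfd(y,y')\leq\sfd(\Pi x,\Pi y)+L^{-3}$.
\end{itemize}
Moreover, for $x\in B_{3L}(z)$ there is $\tau:B_{10}(x)\to\X$ such that:
\begin{itemize}
\item[iv)] $\tau$ changes $\sfd$ and $\delta$ by at most $L^{-3}$, every point of $B_9(\tau x)$ is within $L^{-3}$ of its image, and
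\[
\delta(\tau y,\Pi y)\leq L^{-3},\qquad\sfd(\tau y,\Pi y)\leq\sfd(x,y)+L^{-3}\qquad\forall y\in B_{10}(x).
\]
\end{itemize}
\end{Lemma}
\begin{proof}
Put $\gamma:=L^{-7}$, $\ell:=L^{16}$, $\eps:=L^{-40}$, $\theta:=\eps^A$ and $\bar R:=\ell R/\theta$. Let $\mathcal T$ be the set of 1-Lipschitz $f$ such that $\HH_{\bar R^2}f$ is $\theta$-tight on $B_\ell(z)$, with $\mathcal T:=\emptyset$ if $\bar R>R_*$. We measure lengths and volumes of functions by the semidefinite product $\h_{\bar R^2}\langle\nabla f,\nabla g\rangle(z)$.

Choose $0\leq k\leq n_0$ and $f_1,\dots,f_k\in\mathcal T$ maximizing $\gamma^{-k}\mathrm{vol}(f_1,\dots,f_k)$ up to a factor 2. Each $f_i$ is at distance at least $\gamma/2$ from the span of the others, so that $\Gamma\geq\gamma^2/C$. Apply Proposition \ref{pro:split}; when $k=0$ the only translation is the identity. The points $T_{\Gamma^{-1/2}e_i}z$ lie in $B_2(z)$ and have mutual distances close to $\sqrt2$, so $k<n_0$. By maximality, every $f\in\mathcal T$ is then within $2\gamma$ of the span of the $f_i$.

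Define
\[
W:=\Gamma^{-1/2}U,\qquad a(x):=\Gamma^{-1}(U(z)-U(x)),\qquad\Pi x:=T_{a(x)}x.
\]
We have $|a(x)|\leq CL^{15}$ and $|a(x)|_\Gamma\leq CL$, the latter by \eqref{eq:c}. So all the translations below are defined. The bounds we obtain leave room to make $\Pi$ constant on the pieces of a fine Borel partition.

Property (i) is \eqref{eq:b}. Next, \eqref{eq:d} and \eqref{eq:e} apply to $\sfd_{2^iR}$ whenever $2^i\leq\ell$, and the remaining terms in the series for $\delta$ add up to at most $\sfd/\ell$. Hence (iii) holds with $y':=T_{a(x)-a(y)}x$, and (iv) holds with $\tau:=T_{a(x)}$. For the statement on the image of $\tau$, note that by \eqref{eq:a} and \eqref{eq:b} the map $T_{a(x)}T_{-a(x)}$ moves points by at most $C\sqrt\eps\,\ell=CL^{-4}$.

In (ii) we may assume $\sfd(x,y)\geq L^{-4}$, by (i). Then \eqref{eq:tail} and the choice of $M$ give $f\in\mathcal T$ such that $u:=\HH_{\bar R^2}f$ is $\theta$-tight on $(x,y)$. Let $\sum\alpha_if_i$ be the orthogonal projection of $f$, so that $|\alpha|_\Gamma\leq1$ and $|\alpha|\leq C/\gamma$. By \eqref{eq:c} for $(f_1,\dots,f_k,f)$, the function $u-\alpha\cdot U$ is $3\gamma$-Lipschitz on $B_\ell(z)$. Thus $|W(x)-W(y)|\geq(1-4\gamma)\sfd(x,y)$, and (ii) follows from (i).
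\end{proof}

We now start from a single-scale embedding of Assouad's type and project it at larger and larger lengths.

\begin{Lemma}\label{lem:E}
Let $\eps,\nu,\kappa\in(0,1/10)$ and assume $R_*\geq100$. There is $E:\X\to\ell^p$ with $\sup\|E\|+\Lip E\leq C\eps^{-N}$ such that
\begin{equation}\label{eq:E1}
\|E(x)-E(y)\|\leq C(N,p,\eps,\kappa)\,\delta(x,y)^{1/M^2}\qquad\text{if }\sfd(x,y)\leq1,
\end{equation}
and such that, whenever $\frac12\leq\sfd(x^-,x^+)\leq2$, one of the following holds:
\begin{itemize}
\item[a)] there is $x'$ with $\sfd(x',x^+)\leq\nu+\eps$ and $\delta(x^-,x')\leq\kappa/10$;
\item[b)] there are a functional $\xi$ on $\ell^p$ with $\|\xi\|\leq1$ and functions $h,\bar u$ on $\X$ with $\Lip h\leq1-\nu^2/20$ and $\Lip\bar u\leq1$, such that
\[
\bar u(x^+)-\bar u(x^-)\geq\sfd(x^-,x^+)-\eps,\qquad|\xi\circ E+h-\bar u|\leq\eps\ \text{ on }B_3(x^-).
\]
\end{itemize}
\end{Lemma}
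\begin{proof}
We repeatedly use the following consequence of McShane's formula: if $|g(x)-g(y)|\leq\Lambda\sfd(x,y)+e$ on a set, then $g$ is within $e$ there of a $\Lambda$-Lipschitz function on $\X$.

\medskip\noindent{\bf Construction.} Let $E_{-1}(x):=\big((10-\sfd(x,q))^+\big)_q$, with $q$ ranging over a maximal $\eps/10$-separated set. Its norm and its Lipschitz constant are at most $\Lambda:=C\eps^{-N}$. Fix $L_0$ large in terms of $N,p,\eps,\kappa$, and put $L_{j+1}:=L_j^M$. If $R_*<L_0$ we take $E:=E_{-1}$: then \eqref{eq:E1} follows from \eqref{eq:tail}, and (b) holds with $h=0$ and $\bar u$ a coordinate of $E$. Otherwise let $J$ be the last index with $L_J\leq R_*$.

For $0\leq j\leq J$ take a maximal $L_j$-separated set of points $z$, and functions $\phi_z\geq0$ supported in $B_{2L_j}(z)$ such that $\sum_z\phi_z^p=1$ and $(\phi_z)_z:\X\to\ell^p$ is $C/L_j$-Lipschitz. With $\Pi_z$ given by Lemma \ref{lem:proj} for $L=L_j$, define
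\[
\tilde E_j:=(\phi_z\,E_{j-1}\circ\Pi_z)_z,\qquad E_j:=\HH_{L_j^{-4}}\tilde E_j,\qquad E:=E_J.
\]
All these maps have norm at most $\Lambda$. If $\Lip E_{j-1}\leq2\Lambda$, Lemma \ref{lem:proj}(i) gives
\[
\|\tilde E_j(x)-\tilde E_j(y)\|\leq(\Lip E_{j-1}+C\Lambda/L_j)\,\sfd(x,y)+2\Lambda L_j^{-4}.
\]
Applying \eqref{A:be}--\eqref{A:gauss} after composition with linear functionals, we get
\[
\Lip E_j\leq\Lip E_{j-1}+C\Lambda/L_j,\qquad\|E_j-\tilde E_j\|\leq C\Lambda/L_j^2.
\]
So $\Lip E_j\leq2\Lambda$ for all $j$.

\medskip\noindent{\bf Proof of \eqref{eq:E1}.} For $0\leq i\leq j$ let $\omega_{ij}$ be the supremum of $\|E_j(x)-E_j(y)\|$ over the pairs with
\[
\sfd(x,y)\leq5+2^{-j},\qquad\delta(x,y)\leq\tfrac12(1+2^{i-j})L_i^{-M}.
\]
Lemma \ref{lem:proj}(ii) gives $\omega_{jj}\leq C\Lambda/L_j$. For $i<j$ we pass from $\Pi_zx$ to $\Pi_zy$ through the points $\tau x,\tau y$ of Lemma \ref{lem:proj}(iv). Since $L_j^{-3}\leq2^{-j-1}L_{j-1}^{-M}$, we get
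\[
\omega_{ij}\leq\omega_{i,j-1}+\omega_{j-1,j-1}+C\Lambda/L_j.
\]
Hence $\omega_{iJ}\leq C\Lambda/L_i$. This proves \eqref{eq:E1} when $L_{i+1}^{-M}<2\delta\leq L_i^{-M}$ for some $i\leq J$. If $2\delta>L_0^{-M}$ the bound is trivial. If $2\delta\leq L_{J+1}^{-M}$, then $\sfd\leq4R_*\delta\leq4\sqrt\delta$ by \eqref{eq:tail}, and the Lipschitz bound suffices.

\medskip\noindent{\bf Proof of the alternative.} We argue by induction on $j$. Suppose that for every $z$ with $\phi_z(x^-)>0$ the map $E_{j-1}\circ\Pi_z$ satisfies (b), with data $\xi_z,h_z,\bar u_z$. Then $E_j$ satisfies (b), with an additional error $C\Lambda/L_j$ and with data
\begin{equation}\label{eq:mix}
\xi:=\big(\phi_z^{p-1}(x^-)\xi_z\big)_z,\qquad h:=\sum_z\phi^p_z(x^-)h_z,\qquad\bar u:=\sum_z\phi^p_z(x^-)\bar u_z.
\end{equation}

For $j=0$ we prove the alternative with some room to spare: for $\frac14\leq\sfd(x^-,x^+)\leq\frac52$, on $B_4(x^-)$, and with $\eps/2,\kappa/2$ in place of $\eps,\kappa$. If $\sfd(\Pi_zx^-,\Pi_zx^+)\leq\nu$ for one of the relevant $z$, then (a) holds by Lemma \ref{lem:proj}(iii). Otherwise, for each $z$ let $(\alpha,b)\in\R\times\R^k$ be the unit vector in the direction of
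\[
\big(\sfd(\Pi_zx^-,\Pi_zx^+),\ W(x^+)-W(x^-)\big).
\]
Then $\alpha\geq\nu/3$, so $|b|\leq1-\nu^2/20$. Let $\xi_z$ be $\alpha$ times the coordinate indexed by a point $q$ within $\eps/10$ of $\Pi_zx^+$. By Lemma \ref{lem:proj}(i), up to additive errors $CL_0^{-4}$ the following holds on $B_4(x^-)$: the function $b\cdot W$ is $|b|$-Lipschitz, while $\xi_z\circ E_{-1}\circ\Pi_z+b\cdot W$ is 1-Lipschitz and increases by at least $\sfd(x^-,x^+)-\eps/5$ from $x^-$ to $x^+$. This provides $h_z$ and $\bar u_z$, and \eqref{eq:mix} gives (b).

For $j\geq1$ and each $z$, take the map $\tau$ of Lemma \ref{lem:proj}(iv) at $x^-$ and apply the inductive hypothesis to $(\tau x^-,\tau x^+)$. If (a) holds for some $z$, we pull the point $x'$ back by $\tau$. Otherwise (b) holds for all $z$. We then pull $h,\bar u$ back by $\tau$, observe that
\[
\|E_{j-1}\circ\Pi_z-E_{j-1}\circ\tau\|\leq\omega_{j-1,j-1}\quad\text{on }B_4(x^-),
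\]
and use \eqref{eq:mix}. In this step the bounds on $\Lip h$ and $\Lip\bar u$ are unchanged, while each radius and each error changes by at most $C\Lambda/L_{j-1}$. For $L_0$ large, the sum of these changes fits in the room left at $j=0$.
\end{proof}

\subsection{The map associated with a window}

\begin{Proposition}\label{pro:window}
For every $\eta\in(0,1)$ there is $\theta=\theta(\eta,N,p)\in(0,\eta)$ with the following property. Let $\kappa>0$, $0<r\leq\theta R_*$ and $R\geq r$. Then there is $G_{r,R}:\X\to\ell^p$ such that, with $C'=C'(N,p,\eta,\kappa)$,
\begin{equation}\label{eq:G}
\|G_{r,R}\|\leq C'r,\qquad\|G_{r,R}(x)-G_{r,R}(y)\|^p\leq C'\sfd^{p-1}(x,y)\,\delta_{\theta r,R}(x,y).
\end{equation}
Moreover, suppose that $x\neq y$, that $\|G_{r,R}(x)-G_{r,R}(y)\|\leq\theta\,\sfd(x,y)$, and that one of the following holds:
\begin{itemize}
\item[I)] $r/2\leq\sfd(x,y)\leq r$;
\item[II)] $\sfd(x,y)\leq\theta r$ and $\sfd_{r/\theta}(x,y)\geq(1-\theta)\sfd(x,y)$.
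\end{itemize}
Then there is $w\in\LL_R$ which is $\eta$-tight on $(x,y)$ and $\kappa$-tight on $B_3{}_r(x)$.
\end{Proposition}

It will be important that $\theta$ does not depend on $\kappa$.

\begin{proof}
Rescale so that $r=1$. For a large constant $C_1=C_1(N,p)$ put $\nu:=\eta^2/C_1$ and $\sigma:=\nu^2/C_1$. We shall choose $\theta\leq\sigma/2$, and we may assume $\kappa\leq\nu$. Let $E$ be given by Lemma \ref{lem:E} with $\eps:=\sigma^2$, and set $G:=\HH_{\sigma^2}E$. The two parts of Lemma \ref{lem:smooth}, each used for a time $\sigma^2/2$, give \eqref{eq:G}.

In case (I) put $x^-:=x$ and $x^+:=y$. In case (II) choose $u\in\LL_{1/\theta}$ which is $\theta$-tight on $(x,y)$, apply Proposition \ref{pro:split} to $u$ on $B_1(x)$, and put $x^\pm:=T_{\pm1/2}x$. We first draw a consequence from each alternative of Lemma \ref{lem:E}.

Under (a), let $w\in\LL_R$ realize $\sfd_R(x^-,x')$. Since $\sfd(x^-,x')\geq1/4$ and $\sfd-\sfd_R\leq2\delta$, the function $w$ is $\kappa$-tight on $B_3(x)$, and
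\begin{equation}\label{eq:wa}
w(x^+)-w(x^-)\geq\sfd(x^-,x^+)-5\nu.
\end{equation}
Under (b), the error $e:=\xi\circ E+h-\bar u$ is at most $\sigma^2$ in absolute value on $B_3(x^-)$ and is $C\sigma^{-2N}$-Lipschitz on $\X$. By \eqref{A:rev} and the moment bound of order $4N+4$ in \eqref{A:gauss},
\begin{equation}\label{eq:err}
|\HH_{\sigma^2}e|+|\nabla\HH_{\sigma^2}e|\leq C\sigma\qquad\text{on }B_2(x^-).
\end{equation}

\noindent{\bf Case (I).} Under (b), the bounds \eqref{eq:err} and \eqref{A:gauss} give
\begin{equation}\label{eq:sep}
\xi(G(y)-G(x))\geq(\nu^2/20-C\sigma)\,\sfd(x,y)>\theta\,\sfd(x,y),
\end{equation}
against the assumption. So (a) holds, and by \eqref{eq:wa} $w$ is $\eta$-tight on $(x,y)$.

\medskip\noindent{\bf Case (II).} If $\theta$ is small in terms of $\sigma$, then \eqref{eq:b} gives $|\sfd(x^-,x^+)-1|\leq\sigma^2$ and
\[
\sfd(\cdot,x^\pm)\leq\tfrac12\mp(u-u(x))+\sfd^2(x,\cdot)+\sigma^2\qquad\text{on }B_1(x).
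\]
Let $v$ be 1-Lipschitz with $v(x^+)-v(x^-)\geq\sfd(x^-,x^+)-t$, where $\sigma^2\leq t\leq1$. Then $v$ lies between $v(x^+)-\sfd(\cdot,x^+)$ and $v(x^-)+\sfd(\cdot,x^-)$. So for some constant $c$ we have $|v-u-c|\leq C(t+\sfd^2(x,\cdot))$ on $B_1(x)$, and hence on $\X$. By \eqref{A:rev} and \eqref{A:gauss}, $|\nabla\HH_t(v-u)|\leq C\sqrt t$ on $B_{6\theta}(x)$. As $\Lip(\HH_tu-u)\leq Ct$ by \eqref{A:lap}, we conclude that
\begin{equation}\label{eq:vt}
\HH_tv(y)-\HH_tv(x)\geq(1-C\sqrt t)\,\sfd(x,y).
\end{equation}
Under (b), we use \eqref{eq:vt} with $v=\bar u$ and $t=\sigma^2$. Together with \eqref{eq:err} and $\Lip\HH_{\sigma^2}h\leq1-\nu^2/20$, it gives \eqref{eq:sep} again, a contradiction. Under (a), we use \eqref{eq:vt} with $v=w$ and $t=5\nu$. Since $\Lip(\HH_tw-w)\leq Ct$, the function $w$ is $C\sqrt\nu$-tight on $(x,y)$, and $C\sqrt\nu\leq\eta$ for $C_1$ large.
\end{proof}

\section{From single windows to the embedding}\label{sec:proof}

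\subsection{Counting the surviving directions}

For $1\leq k\leq n_0$ and $r\leq\min\{R,R_*\}$, let $\lambda_k(x;r,R)$ be the minimum of $1$ and of
\[
\frac1r\inf_{x_0,\dots,x_k}\Big\{\sfd(x,x_0)+\sum_{i=1}^k\big(|\sfd(x_0,x_i)-r|+|\sfd_R(x_0,x_i)-r|\big)+\sum_{1\leq i<j\leq k}|\sfd(x_i,x_j)-\sqrt2\,r|\Big\}.
\]
This is small when there are $k$ orthogonal directions at $x$ which lose almost nothing over the window $[r,R]$. By the choice of $n_0$ we always have $\lambda_{n_0}\geq1/4$.

\begin{Lemma}\label{lem:clock}
For every $c>0$ there is $\zeta=\zeta(c,N,p)\in(0,1)$ such that
\[
\rho_R(x,y)\leq\zeta r\qquad\Longrightarrow\qquad|\lambda_k(x;r,R)-\lambda_k(y;r,R)|\leq c.
\]
\end{Lemma}
\begin{proof}
Let $r=1$, so that $g:=\lambda_k(\cdot\,;1,R)$ is 1-Lipschitz. We claim that $|g(x)-g(y)|\leq C\delta^{1/(8A)}$ when $d:=\sfd(x,y)\leq1$, where $\delta:=\delta_R(x,y)$. We may assume that $\delta$ is small and that $d\geq\sqrt\delta$. Put $\theta:=\delta^{1/8}$ and $\eps:=\theta^{1/A}$. By \eqref{eq:tail} some $u\in\LL_{R/\theta^2}$ is $\theta$-tight on $(x,y)$. Apply Proposition \ref{pro:split} on $B_4(x)$. By \eqref{eq:b} we have $\sfd(T_dx,y)\leq C\eps$, and by \eqref{eq:e} the map $T_d$ changes $\sfd$ and $\sfd_R$ by at most $4\eps$. Transporting competitors by $T_d$ gives $g(y)\leq g(x)+C\eps$, and the claim follows by symmetry.

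Lemma \ref{lem:smooth}(i) now gives $|g(x)-g(y)|\leq C\sigma+C(N,p,\sigma)\rho_R(x,y)$ for every $\sigma\in(0,1]$, which implies the statement.
\end{proof}

The next lemma says that if at most $k$ directions survive a window, and $k$ directions survive a much longer one, then every survivor of the first window almost survives the second.

\begin{Lemma}\label{lem:rank}
For $c,\eta\in(0,1)$ there is $c'=c'(c,\eta,N)\in(0,c)$ with the following property. Let $0\leq k<n_0$ and $r\leq c'R$. Assume that $\lambda_{k+1}(x;r,R)\geq c$ and that $w\in\LL_{R/c'}$ is $c'$-tight on $B_r(x)$. Then $k\geq1$. If in addition $\lambda_k(x;s,R')\leq c'$ for some $s\leq12r$ and $R'\geq R/c'$, then
\[
w(y)-w(x)\leq\sfd_{c'R'}(x,y)+\eta\,\sfd(x,y)\qquad\forall y\in B_r(x).
\]
\end{Lemma}
\begin{proof}
We write $o(1)$ for quantities which tend to $0$ with $c'$, uniformly once $c,\eta,N$ are fixed. Proposition \ref{pro:split} applied to $w$, with the competitors $x$ and $T_rx$, gives $\lambda_1(x;r,R)=o(1)$. So $k\geq1$.

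Choose almost optimal $x_0,\dots,x_k$ for $\lambda_k(x;s,R')$, and let $u_i\in\LL_{R'}$ realize $\sfd_{R'}(x_0,x_i)$. Put $U:=(u_1,\dots,u_k)$. We apply Proposition \ref{pro:split} to $(U,w)$ with $z=x$ and $\bar R=R/c'$, and to $U$ alone with $\ell=3s$. Note that the matrix $\Gamma$ does not depend on $\ell$. For $\ell=3s$, \eqref{eq:b} gives $\sfd(T_{se_i}x_0,x_i)=o(1)s$, and then $\sfd^2(x_i,x_j)=(2-2\Gamma_{ij}+o(1))s^2$. Hence the block $(\Gamma_{ij})_{i,j\leq k}$ equals ${\rm Id}+o(1)$. The same argument applies to the matrix of $U$ computed with $\bar R=R'$.

Put $\alpha_i:=\Gamma_{i,k+1}$, so that $|\alpha|\leq1+o(1)$. Suppose that $|(-\alpha,1)|_\Gamma\geq\eta/4$. Then $\Gamma\geq\eta^2/C$. With $\ell=Cr/\eta$, the competitors $x$ and $T_{r\Gamma^{-1/2}e_i}x$, $i\leq k+1$, give $\lambda_{k+1}(x;r,R)=o(1)$ by \eqref{eq:d}. This is a contradiction. Hence $|(-\alpha,1)|_\Gamma<\eta/4$, and by \eqref{eq:c} the function $w-\alpha\cdot U$ is $\eta/2$-Lipschitz on $B_r(x)$. Finally, \eqref{eq:c} for $U$ with $\bar R=R'$ gives
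\[
\alpha\cdot(U(y)-U(x))\leq\sfd_{c'R'}(x,y)+o(1)\,\sfd(x,y).\qedhere
\]
\end{proof}

\subsection{Stopping scales}

From now on $R_*=1$, and `dyadic' means `an integer power of 2'. We fix constants, depending only on $N$ and $p$, in the following order.
\begin{itemize}
\item[-] Put $\theta_{-1}:=1$. For $k=0,\dots,n_0$ let $\eta_k:=\theta_{k-1}/2$, and let $\theta_k:=\theta(\eta_k)$ be given by Proposition \ref{pro:window}.
\item[-] Put $c_{n_0-1}:=1/8$. For $k=n_0-1,\dots,0$ let $c_{k-1}:=c'(c_k/2,\eta_k)$ be given by Lemma \ref{lem:rank}.
\item[-] Let $\kappa\leq\min\{c_{-1},1/20\}$ be dyadic, and let $\zeta:=\zeta(c_0/2)$ be given by Lemma \ref{lem:clock}.
\end{itemize}
We write $G^k_{r,R}$ for the map of Proposition \ref{pro:window} with parameters $\eta_k,\kappa$. We also fix a bottom scale $r_-\in(0,\kappa)$. No constant will depend on it.

Fix a level $0\leq k<n_0$ and a dyadic $R\in[r_-/\kappa,2]$. Let $b(z)$ be the largest dyadic $r\in(r_-,\kappa R]$ with $\lambda_{k+1}(z;r,R)>c_k$, and let $b(z):=r_-$ if there is none. We regularize this stopping scale by setting
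\[
\varrho(x):=\sup_{z\in\X}\big(b(z)-\zeta^{-1}\rho_R(x,z)\big)\in[b(x),\kappa R].
\]
The function $\varrho$ is $\zeta^{-1}$-Lipschitz with respect to $\rho_R$, hence with respect to $\sfd$. So for a small constant $\sigma$ we have $|\h_{(\sigma r)^2}\varrho-\varrho|\leq r/100$ for all $r\leq1$. Fix a Lipschitz function $\chi:\R\to[0,1]$ equal to 1 on $[\frac35,\frac32]$ and vanishing outside $[\frac12,2]$. For dyadic $r\in(r_-/3,3\kappa R)$ put
\[
\psi_r:=\chi\big(r^{-1}\h_{(\sigma r)^2}\varrho\big),\qquad\phi_{R\to r}:=\psi_r\Big(\sum_{r'}\psi_{r'}^p\Big)^{-1/p}.
\]
At each point some $\psi_r$ equals 1, and $\psi_r(x)>0$ forces $r/3<\varrho(x)<3r$.

\begin{Lemma}\label{lem:trans}
We have $\sum_r\phi_{R\to r}^p=1$. If $\phi_{R\to r}(x)>0$, then:
\begin{itemize}
\item[i)] $\lambda_{k+1}(x;s,R)\leq c_k$ for every dyadic $s\in[3r,\kappa R]$;
\item[ii)] if $r\geq6r_-$, there is $\bar r\in[r/6,\kappa R]$ with $\lambda_{k+1}(x;\bar r,R)\geq c_k/2$.
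\end{itemize}
Moreover, for every $x$ and every $y$ sufficiently close to $x$,
\begin{equation}\label{eq:phi}
\sum_rr^p|\phi_{R\to r}(x)-\phi_{R\to r}(y)|^p\leq C\,\sfd^{p-1}(x,y)\sum_r\phi^p_{R\to r}(x)\,\delta_{\sigma r/12,R}(x,y).
\end{equation}
\end{Lemma}
\begin{proof}
Point (i) holds because $s>\varrho(x)\geq b(x)$. For (ii), choose $z$ with $b(z)-\zeta^{-1}\rho_R(x,z)\geq\varrho(x)/2$ and put $\bar r:=b(z)$. Then $\bar r>r/6\geq r_-$ and $\rho_R(x,z)\leq\zeta\bar r$, so Lemma \ref{lem:clock} applies. For $y$ close to $x$, only indices $r\in(\varrho(x)/4,4\varrho(x))$ contribute to the left-hand side of \eqref{eq:phi}. By Lemma \ref{lem:smooth}(ii), that side is at most $C\sfd^{p-1}\delta_{\sigma\varrho(x)/4,R}$, and \eqref{eq:phi} follows.
\end{proof}

A \emph{chain} of level $k$ is a sequence $\mathbf b=(R_0,\dots,R_m)$ with $m\geq1$ and $R_0=2$, such that each $\phi_{R_{i-1}\to R_i}$ is defined. There are finitely many chains, and $R_i\leq R_{i-1}/4$ along each of them. A chain is \emph{complete} if $R_m<r_-/\kappa$. Put
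\[
\Phi_{\mathbf b}:=\prod_{i=1}^m\phi_{R_{i-1}\to R_i},\qquad G_{\mathbf b}:=G^k_{\kappa\theta_kR_m,\;R_{m-1}/\kappa},\qquad F_k:=\big(\Phi_{\mathbf b}G_{\mathbf b},\ R_m\Phi_{\mathbf b}\big)_{\mathbf b},
\]
where $\mathbf b$ ranges over all chains of level $k$. For each $x$, the numbers $\Phi_{\mathbf b}^p(x)$ define a probability on complete chains, with expectation $\E_x$. For a general chain, $\Phi^p_{\mathbf b}(x)$ is the probability of beginning with $\mathbf b$.

Finally, with $D:=10/(\kappa\theta_{n_0}^2)$, define
\[
F_{n_0}:=\big(G^{n_0}_{r,4Dr}\big)_{r\text{ dyadic},\ r_-\leq r\leq\theta_{n_0}},\qquad F:=(F_0,\dots,F_{n_0}):\X\to\ell^p.
\]

\subsection{Proof of the main theorem}

\begin{Proposition}[Upper bound]\label{pro:up}
The map $F$ is $C$-Lipschitz.
\end{Proposition}
\begin{proof}
Let $(R_m)$ be a sequence decreasing at least by a factor 2 at each step, and let $a\leq1\leq a'$. The intervals $[aR_m,2^ia'R_{m-1}]$ overlap at most $C(a,a')(1+i)$ times. Since $R\mapsto\sfd_R$ is monotone,
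\begin{equation}\label{eq:telescope}
\sum_m\delta_{aR_m,a'R_{m-1}}\leq C(a,a')\,\sfd.
\end{equation}
Together with \eqref{eq:G} this settles $F_{n_0}$.

Let $k<n_0$. As $\X$ is geodesic, it is enough to estimate $\|F_k(x)-F_k(y)\|$ for $y$ close to $x$. Since $\|G_{\mathbf b}\|\leq CR_m$,
\[
\|F_k(x)-F_k(y)\|^p\leq C\sum_{\mathbf b}\Phi^p_{\mathbf b}(x)\|G_{\mathbf b}(x)-G_{\mathbf b}(y)\|^p+C\sum_{\mathbf b}R_m^p|\Phi_{\mathbf b}(x)-\Phi_{\mathbf b}(y)|^p.
\]
The first sum is the expectation of a sum along a complete chain, so it is at most $C\sfd^p(x,y)$ by \eqref{eq:G} and \eqref{eq:telescope}. For the second, write $\phi_i:=\phi_{R_{i-1}\to R_i}$. Changing one factor at a time, and using $R_m\leq4^{i-m}R_i$ and convexity, we get
\[
R_m^p|\Phi_{\mathbf b}(x)-\Phi_{\mathbf b}(y)|^p\leq C\sum_{i=1}^m4^{i-m}\Big(\prod_{j<i}\phi_j^p(x)\Big)R_i^p|\phi_i(x)-\phi_i(y)|^p\prod_{j>i}\phi_j^p(y).
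\]
For fixed $i$ and $m$, the sum of the last product over $R_{i+1},\dots,R_m$ is at most 1. We then sum over $m\geq i$ and apply \eqref{eq:phi}. The second sum is thus at most
\[
C\,\sfd^{p-1}(x,y)\,\E_x\sum_i\delta_{\sigma R_i/12,R_{i-1}}(x,y)\leq C\,\sfd^p(x,y).\qedhere
\]
\end{proof}

\begin{Proposition}[Lower bound]\label{pro:low}
If $r_-\leq\sfd(x,y)\leq\kappa/(4D)$, then $\|F(x)-F(y)\|\geq\sfd(x,y)/C$.
\end{Proposition}
\begin{proof}
Put $d:=\sfd(x,y)$ and suppose that $\|F(x)-F(y)\|\leq cd$ for a small constant $c$. Thanks to the coordinates $R_m\Phi_{\mathbf b}$, for $k<n_0$ we have
\[
\sum_{\mathbf b}\Phi_{\mathbf b}^p(x)\|G_{\mathbf b}(x)-G_{\mathbf b}(y)\|^p\leq C\|F_k(x)-F_k(y)\|^p.
\]
The left-hand side is an expectation over complete chains. So, if $c$ is small enough, at each level $k$ there is a complete chain with positive weight at $x$, all of whose initial segments $\mathbf b$ satisfy
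\begin{equation}\label{eq:fail}
\|G_{\mathbf b}(x)-G_{\mathbf b}(y)\|\leq\theta_kd.
\end{equation}

Let $s\in[Dd,2Dd)$ be dyadic. Since $\sfd_2=0$, at the first step of a chain we have $b\equiv2\kappa$. So the term following $R_0$ in the chosen chain exceeds $2\kappa/3>s$, while its last term is less than $r_-/\kappa\leq s$. Let $r_k$ be its last term which is at least $s$, and let $r_k^+$ be the preceding one. The term following $r_k$ is at most $s/2$, so Lemma \ref{lem:trans} gives
\begin{align}
&\lambda_{k+1}(x;2s,r_k)\leq c_k&&\text{if }2s\leq\kappa r_k,\label{eq:many}\\
&\lambda_{k+1}(x;\bar r_k,r^+_k)\geq c_k/2&&\text{for some }\bar r_k\in[r_k/6,\kappa r_k^+].\label{eq:few}
\end{align}
We prove by downward induction on $k<n_0$ that
\begin{equation}\label{eq:Sk}
\sfd_{\kappa r_k}(x,y)\geq(1-\theta_k)\,d.
\end{equation}

Let $k=n_0-1$. Since $\lambda_{n_0}\geq1/4$, \eqref{eq:many} forces $\kappa r_k<2s\leq4Dd$. Apply case (I) of Proposition \ref{pro:window} to the component of $F_{n_0}$ with $r/2<d\leq r$. It gives $\sfd_{4Dd}(x,y)\geq(1-\eta_{n_0})d$, which implies \eqref{eq:Sk}.

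Now assume \eqref{eq:Sk} for some $k\geq0$. The choice of $D$ gives $d\leq\kappa\theta_k^2r_k$. By \eqref{eq:fail}, case (II) of Proposition \ref{pro:window} applies to $G^k_{\kappa\theta_kr_k,\,r_k^+/\kappa}$. We obtain $w\in\LL_{r_k^+/\kappa}$ which is $\eta_k$-tight on $(x,y)$ and $\kappa$-tight on $B_{\bar r_k}(x)$. By \eqref{eq:few} and the first conclusion of Lemma \ref{lem:rank}, we must have $k\geq1$.

If $\kappa r_{k-1}\leq r_k^+/\kappa$, then $w$ itself proves \eqref{eq:Sk} for $k-1$. Otherwise $\kappa r_{k-1}\geq2s$, and \eqref{eq:many} at level $k-1$ gives $\lambda_k(x;2s,r_{k-1})\leq c_{k-1}$. Since $2s\leq12\bar r_k$, the second conclusion of Lemma \ref{lem:rank} applies with $R=r_k^+$ and $R'=r_{k-1}$. It gives
\[
\sfd_{\kappa r_{k-1}}(x,y)\geq w(y)-w(x)-\eta_kd\geq(1-\theta_{k-1})\,d.
\]
This completes the induction. Thus \eqref{eq:Sk} holds for $k=0$, whereas we have just seen that it implies $k\geq1$. This contradiction proves the statement.
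\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $8AM^2=C_0N^3$ for an absolute constant $C_0$. A separable metric space embeds into $L^p(0,1)$ with a given distortion as soon as all its finite subsets do. Indeed, ultraproducts of $L^p$ spaces are $L^p$ spaces, and their separable subspaces embed isometrically into $L^p(0,1)$ (see \cite{BL}). So it is enough to embed a finite set $S$.

After rescaling, and with $r_-$ small enough, Propositions \ref{pro:up} and \ref{pro:low} give a $C$-Lipschitz map $F:S\to\ell^p$ such that $\|F(x)-F(y)\|\geq\sfd(x,y)/C$ whenever $\sfd(x,y)\leq R_*/C$. If $K=0$ we may take $R_*$ as large as we like, and (i) follows. If $K<0$ we take $R_*:=|K|^{-1/2}$ and add the coordinates $\sfd(\cdot,q)$, with $q$ in a maximal $R_*/(4C)$-separated subset of $S$. For each remaining pair $(x,y)$, one of these coordinates differs by at least $\sfd(x,y)/2$. By Bishop--Gromov their number is bounded in terms of $N$ and $|K|(\operatorname{diam}S)^2$.
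\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $p\geq2$, the binary tree of depth $m$ requires distortion at least $c_p(\log m)^{1/p}$ in $L^p$ (Bourgain \cite{Bo}, Matou\v sek \cite{Ma}). This gives (i).

A group as in (ii) has polynomial growth, because $\X$ is doubling. So it is virtually nilpotent \cite{Gr}, and its asymptotic cone is a Carnot group, which is abelian only if the group is virtually abelian \cite{Pa}. By Theorem \ref{thm:main}, this cone has a bi-Lipschitz embedding into an ultrapower of $L^p$, which is reflexive. By Pansu's differentiation theorem for targets with the Radon--Nikodym property \cite{CK}, the cone is abelian.
\end{proof}

\section{Failure of embeddability for $p<4$}\label{sec:neg}

Let $\He$ be the five-dimensional Heisenberg group, with left-invariant fields $X_1,Y_1,X_2,Y_2,Z$ whose only non-trivial brackets are $[X_i,Y_i]=Z$. We equip it with the Carnot--Carath\'eodory distance and write $Z^t:=\exp(tZ)$.

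We use two known inequalities for compactly supported Lipschitz maps $f$, in which $\nabla_{\He}$ is the horizontal gradient. The first is due to Lafforgue--Naor \cite{LN}. It holds on the three-dimensional Heisenberg group, for $L^p$-valued maps with $1<p<\infty$ and $q:=\max\{p,2\}$:
\[
\int_0^\infty\!\!\int\|f(gZ^t)-f(g)\|^q\,\d g\,\frac{\d t}{t^{1+q/2}}\leq C_p\int\|\nabla_{\He}f\|^q\,\d g.
\]
The second is due to Naor--Young \cite{NY}. It holds on $\He$ for real valued maps, and hence for $L^1$-valued ones by Minkowski's inequality:
\[
\bigg(\int_0^\infty\Big(\int\|f(gZ^t)-f(g)\|\,\d g\Big)^2\frac{\d t}{t^2}\bigg)^{1/2}\leq C\int\|\nabla_{\He}f\|\,\d g.
\]
Now let $1\leq p<\infty$ and let $f$ be a 1-Lipschitz map from the ball $B_{4\varrho}(e)\subset\He$ to $L^p$. Suppose that $\|f(gZ^t)-f(g)\|\geq\omega(t)$ for all $g\in B_\varrho(e)$ and $t\leq c\varrho^2$. Multiply $f-f(e)$ by a cut-off function at scale $\varrho$ and apply one of the two inequalities, restricting to a three-dimensional subgroup if $p>1$. We get
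\begin{equation}\label{eq:vh}
\int_0^{c\varrho^2}\Big(\frac{\omega(t)}{\sqrt t}\Big)^q\frac{\d t}t\leq C_p,\qquad q=\max\{p,2\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
In this proof $c,C$ are absolute constants. For $u>0$ put
\[
l(u):=\sqrt{100+\log^2u},\qquad{\sf a}(u):=\frac1{l(u)\log^2l(u)}.
\]
Then $\int_0^\infty{\sf a}(u)\,\d u/u<\infty$, while for $q<4$ the integral $\int{\sf a}(u)^{q/4}\,\d u/u$ diverges both at $0$ and at $\infty$. As a function of $\log u$, the function $\log{\sf a}$ has first derivative at most $1/5$ in absolute value, and bounded second derivative.

\medskip\noindent{\bf The manifolds.} Let $\lambda\geq1$, let $r$ be the radial coordinate of $\R^{m+1}$, and set
\[
s:=\sqrt{1+r^2},\quad\alpha:={\sf a}(s/\lambda),\quad\psi:=\frac r{\sqrt s},\quad a:=\exp\int_{s/\lambda}^\infty{\sf a}(u)\frac{\d u}u,\quad b:=\frac{\sqrt\alpha}s.
\]
Let $\mathcal M_\lambda$ be $\R^{m+1}\times\He$ with the metric $\d r^2+\psi^2g_{S^m}+g_r$, where $g_r$ is the left-invariant metric for which $X_i/a$, $Y_i/a$, $Z/b$ are orthonormal. This metric is smooth and complete, and $1\leq a\leq C$.

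The Ricci tensor is diagonal in the natural frame. The radial mixed terms vanish because the second fundamental forms of the level sets of $r$ are diagonal, while the operators ${\rm ad}$ are strictly triangular. With $h:=m\psi'/\psi+4a'/a+b'/b$, the eigenvalues are
\begin{align*}
\Ric_r&=-m\frac{\psi''}\psi-4\frac{a''}a-\frac{b''}b,&
\Ric_{S}&=(m-1)\frac{1-\psi'^2}{\psi^2}-\frac{\psi''}\psi-\frac{\psi'}\psi\Big(4\frac{a'}a+\frac{b'}b\Big),\\
\Ric_{X,Y}&=-\frac{b^2}{2a^4}-\Big(\frac{a'}a\Big)'-h\frac{a'}a,&
\Ric_Z&=\frac{b^2}{a^4}-\Big(\frac{b'}b\Big)'-h\frac{b'}b.
\end{align*}
Direct computation gives
\[
0<\psi'\leq1,\qquad\frac{r\psi'}\psi\geq\frac12,\qquad-\frac{\psi''}\psi=\frac{6+r^2}{4s^4}\geq\frac1{4s^2},\qquad\frac{a'}a=-\frac{\alpha r}{s^2},\qquad\frac{b'}b=-\frac{\beta r}{s^2},
\]
where $\frac9{10}\leq\beta\leq\frac{11}{10}$, $|r\beta'|\leq C$ and $|r\alpha'|\leq\alpha$. In particular $rh\geq m/2-C$. Therefore
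\[
s^2\Ric_r\geq\frac m4-C,\quad s^2\Ric_S\geq\frac14,\quad s^2\Ric_{X,Y}\geq\Big(\frac m2-C\Big)\alpha,\quad s^2\Ric_Z\geq\frac m4-C.
\]
We fix $m$ so large that $\Ric>0$ on $\mathcal M_\lambda$ for every $\lambda$, and put $n:=m+6$.

\medskip\noindent{\bf Central displacements.} Consider a curve of length at most $\rho$, with $\rho\geq1$, joining $(0,g)$ to $(0,gZ^t)$. It stays in $\{r\leq\rho\}$. Its projection to $\He/\exp(\R Z)=\R^4$ is a closed curve of length at most $\rho$, because $a\geq1$. The number $t$ is the integral of the $Z$-component of the velocity plus a signed area enclosed by this projection. As $b$ is decreasing,
\[
t\leq\frac\rho{b(\rho)}+\rho^2\leq\frac{C\rho^2}{\sqrt{{\sf a}(\rho/\lambda)}}.
\]
Let $j_\lambda:\He\to\lambda^{-1}\mathcal M_\lambda$ be the Carnot dilation by $\lambda$, followed by $g\mapsto(0,g)$. This map is $C$-Lipschitz. Since ${\sf a}(\rho)$ and ${\sf a}(t)$ are comparable when $\rho=\sqrt t\,{\sf a}(t)^{1/4}$, the last inequality gives
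\begin{equation}\label{eq:central}
\sfd\big(j_\lambda(g),j_\lambda(gZ^t)\big)\geq c\sqrt t\,{\sf a}(t)^{1/4}\qquad\text{whenever the right-hand side exceeds }1/\lambda.
\end{equation}

\noindent{\bf Conclusion.} Let $1\leq p<4$, so that $q<4$. Suppose that $F$ is a bi-Lipschitz embedding of $\mathcal M:=\mathcal M_1$ into $L^p$. Apply \eqref{eq:vh} to a multiple of $F\circ j_1$ and let $\varrho\to\infty$. By \eqref{eq:central} we get $\int^\infty{\sf a}(t)^{q/4}\,\d t/t<\infty$, a contradiction.

By Gromov's compactness theorem, along a sequence $\lambda\to\infty$ the spaces $(\lambda^{-1}\mathcal M_\lambda,j_\lambda(e))$ converge to some $(\X,o)$, and the maps $j_\lambda$ converge to a Lipschitz map $j:\He\to\X$. This map satisfies \eqref{eq:central} for all $t>0$. If a ball centred at $o$ embedded into $L^p$, then \eqref{eq:vh} with $\varrho$ small would give $\int_0{\sf a}(t)^{q/4}\,\d t/t<\infty$, again a contradiction.
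\end{proof}

\appendix
\section{Facts about $\RCD$ spaces used in the paper}

Let $\X,K,N,R_*$ be as in Setting \ref{set}. The space $\X$ is proper and geodesic. By Bishop--Gromov, $\mm(B_R(x))\leq C(R/r)^N\mm(B_r(x))$ for $r\leq R\leq100R_*$. If $u$ is Lipschitz and $|\nabla u|\leq\Lambda$ a.e.\ on $B_{3r}(x)$, then $u$ is $\Lambda$-Lipschitz on $B_r(x)$ \cite{AGS}.

\subsection{Heat flow and Bochner inequality}

Let $0<t\leq R_*^2$, let $f$ be Lipschitz, and let $g$ be Borel with at most polynomial growth. The Bakry--\'Emery estimate and the reverse Poincar\'e inequality \cite{AGS} read
\begin{align}
|\nabla\HH_tf|^2&\leq\h_t(|\nabla f|^2),\label{A:be}\\
t|\nabla\h_tg|^2&\leq C\,\h_t(g^2).\label{A:rev}
\end{align}
The two-sided Gaussian bounds on the heat kernel \cite{JLZ} give, for every $j\geq0$,
\begin{equation}\label{A:gauss}
\h_t(\sfd^j(x,\cdot))(x)\leq C(N,j)\,t^{j/2},\qquad\fint_{B_{\sqrt t}(x)}|g|\,\d\mm\leq C\,\h_t|g|(x).
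\end{equation}
The Gaussian bound on the time derivative of the kernel \cite{JLZ} gives $\sqrt t\,|\Delta\h_tf|\leq C\Lip f$. Combining it with \eqref{A:rev}, for $u\in\LL_R$ with $0<R\leq R_*$ we obtain
\begin{equation}\label{A:lap}
|\Delta u|\leq C/R,\qquad\Lip(\HH_tu-u)\leq Ct/R^2.
\end{equation}
By Savar\'e \cite{Sa}, the measures $\pp_t[x]$ and $\pp_t[y]$ admit a coupling $(Z,Z')$ with
\begin{equation}\label{A:coup}
\sfd(Z,Z')\leq e^{-Kt}\sfd(x,y)\quad\text{almost surely}.
\end{equation}

For $r\leq R_*$ there is a cut-off function $\chi$ equal to 1 on $B_r(x)$ and supported in $B_{3r/2}(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\leq C$ \cite{MN}. A Lipschitz function $u$ with bounded Laplacian belongs locally to $H^{2,2}(\X)$, and the Bochner inequality of \cite{Gi} gives
\begin{equation}\label{A:boch}
\int\chi|\Hess u|^2\,\d\mm\leq\int\Big(\tfrac12\Delta\chi\,(|\nabla u|^2-1)+\Delta u\,{\rm div}(\chi\nabla u)-K\chi|\nabla u|^2\Big)\d\mm.
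\end{equation}

\subsection{Flows and optimal transport}

The measures below are probability measures with bounded density and compact support.
\begin{itemize}
\item[(F1)] For $u,\chi$ as above, the field $V:=\chi\nabla u$ has a regular Lagrangian flow. In time $\tau$ it increases densities at most by the factor $\exp(\tau\|{\rm div}V\|_\infty)$ \cite{AT}. If $\nu_\tau$ is transported by this flow, then for a.e.\ $\tau$
\[
\frac\d{\d\tau}\frac12W_2^2(\mu,\nu_\tau)=\int\langle V,\nabla\varphi_\tau\rangle\,\d\nu_\tau,
\]
where $\varphi_\tau$ is a Kantorovich potential from $\nu_\tau$ to $\mu$ \cite{GH}.
\item[(F2)] If $\mu_0,\mu_1\leq\Lambda\mm$ are supported in a ball of radius $R_*$, the $W_2$-geodesic between them satisfies $\mu_t\leq C\Lambda\mm$ \cite{Ra}.
\item[(F3)] (Gigli--Tamanini \cite{GT}.) If $(\mu_t)$ is a $W_2$-geodesic and $v\in H^{2,2}(\X)$, then $t\mapsto\int v\,\d\mu_t$ is of class $C^2$ on $[0,1]$. Its first and second derivatives are
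\[
\int\langle\nabla v,\nabla\phi_t\rangle\,\d\mu_t\qquad\text{and}\qquad\int\Hess v(\nabla\phi_t,\nabla\phi_t)\,\d\mu_t,
\]
where $(t-s)\phi_t$ is a Kantorovich potential from $\mu_t$ to $\mu_s$ for some $s\neq t$.
\end{itemize}

\end{document}
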